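\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\Cost}{\mathsf{Cost}}
\newcommand{\Ent}{\mathsf{Ent}}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\xrightarrow[n]{(d)}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm d}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Vol}{Vol}

\title{Dispersion by random walks in every dimension:\\ exact solution, fractal free sets and a Liouville limit}
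\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cars arrive one by one at uniform sites of the torus $(\Z/n\Z)^d$, which has $N=n^d$ sites, and each performs a random walk until it finds a free site. For $d=1$ this is one of the dispersion models of Marckert and Varin, and its phase transition is described by the additive coalescent. We determine the transition, and the limit law of the total cost, in every dimension.

We first show that, for any finite Markov chain, the free set evolves exactly as that of a fluid spreading over sites with independent exponential capacities. This expresses the law of the occupied set as the volume of a polytope, and the mean cost as an expected maximum.

We then consider the torus when $\lambda\sqrt N$ sites are left. For $d\le3$ the free set converges to the contact set of an obstacle problem driven by white noise. For $d=2,3$ we prove that this set has Hausdorff dimension $d/2$. For $d=4$ the empirical measure of the free sites converges to the solution of the elliptic Liouville equation driven by white noise. The very last free sites are then independent samples from a Gaussian multiplicative chaos, and the total cost has randomly shifted Gumbel fluctuations. For the simple walk on the four-dimensional torus this cost is equivalent to $(g+1/(\pi^2g))N\log N$, where $g$ is the Green function of $\Z^4$ at the origin. For $d\ge5$ the last sites are uniform and the fluctuations are Gumbel.
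\end{abstract}

\section{Introduction}

Unit masses are dropped one after another on a medium, and each wanders until it reaches a spot that no earlier mass has taken. One may picture molecules diffusing in a porous solid until they are adsorbed, or drivers searching at random in a parking lot. We use the second vocabulary. There are three basic questions:\\
$(a)$ what is the law of the occupied set after $k$ arrivals?\\
$(b)$ what does the free set look like when the medium is almost full?\\
$(c)$ what is the total distance travelled, that is, the cost of the construction?

On the circle all three have precise answers. They were found first for cars driving in a fixed direction \cite{KW,FPV,CL}. Marckert and Varin \cite{MV} showed that the answers to $(a)$ and $(b)$ are the same for a very large class of policies, including random walks, and they answered $(c)$ for general unitary costs. Their arguments use the fact that occupied components are intervals. They close their paper by pointing out that this exact universality fails on a two-dimensional torus, and by suggesting that particular models might still be analysed there.

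We answer the three questions in every dimension for cars that perform random walks.

\subsection{Content of the paper and organisation}

The models are defined in Section \ref{sec:model}. There are three main results.
\begin{itemize}
\item Theorem \ref{th:exact} holds for any finite Markov chain. It identifies the parking process with a fluid model whose only randomness is one exponential variable per site. It is proved in Section \ref{sec:proofexact}.
\item Theorem \ref{th:low} gives the scaling limit of the free set and of the cost for $d\le3$. The limiting set does not depend on the walk, and for $d=2,3$ we compute its dimension. The proof is in Section \ref{sec:low}.
\item Theorem \ref{th:high} treats $d\ge4$. In dimension four the limit is built from a Gaussian multiplicative chaos whose parameter depends on the walk. The proof is in Sections \ref{sec:high} and \ref{sec:cost}.
\end{itemize}
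Both asymptotic results rest on a variational problem, introduced in Section \ref{sec:var}. The appendices contain a table of notation and routine Green function estimates.

\subsection{Markovian dispersion models}\label{sec:model}

Let $V$ be a set of $N$ sites, $P$ an irreducible Markov kernel on $V$, and $\nu$ a probability measure on $V$. At first every site is free. Each car in turn starts from an independent site with law $\nu$, moves according to $P$, and parks on the first free site it visits, which may be its starting point. We write $F^{(k)}$ and $O^{(k)}$ for the free and occupied sets after $k$ cars, and $\Cost(k)$ for the total number of steps made by these cars.

Let $\tau_F\ge0$ be the hitting time of a non-empty set $F$, and set
\[h(F)=\E_\nu[\tau_F],\qquad h^*(F)=\max_x\E_x[\tau_F],\qquad H(y,z)=\E_y[\tau_{\{z\}}].\]
Measures on $V$ are row vectors, and $|\mu|$ denotes the total mass of a measure $\mu$.

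\paragraph{The torus.} In the asymptotic results $V=\T_n:=(\Z/n\Z)^d$, the law $\nu$ is uniform, and $P$ is the kernel of a random walk. Its step law is fixed, symmetric, carried by a finite subset of $\Z^d\setminus\{0\}$ which generates $\Z^d$, and has covariance matrix $2\kappa I$. Thus $\kappa\ge1/(2d)$, with equality for the simple random walk. On $\T:=(\R/\Z)^d$ we consider the empirical measure of the last $j$ free sites,
\[\rho_n^{(j)}=\frac1j\sum_{x\in F^{(N-j)}}\delta_{x/n}.\]

\subsection{Main exact results}

Give the sites independent capacities $E=(E_x)_{x\in V}$, exponential with mean one, and let $T=|E|$. Pour a quantity $t\nu(x)$ of fluid on each site $x$, and let every full site pass its excess on according to $P$. If $u(x)$ is the quantity emitted by $x$ and $r(x)$ is the room left at $x$, then
\begin{equation}\label{eq:fluid}
r=E-t\nu+u(I-P),\qquad u\ge0,\qquad r\ge0,\qquad u(x)r(x)=0\ \text{ for all }x.
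\end{equation}

\begin{theo}\label{th:exact}
For $0\le t<T$ the system \eqref{eq:fluid} has a unique solution $(u_t,r_t)$, which extends continuously to $t=T$. Let $F(t)=\{x:r_t(x)>0\}$.
\begin{enumerate}
\item[(i)] Almost surely $F(t)$ loses its sites one by one, at times $t_1<\dots<t_N=T$. With $t_0=0$, the sequence $(F(t_k))_{0\le k\le N}$ has the law of $(F^{(k)})_{0\le k\le N}$. The variables $\xi_k=t_{k+1}-t_k$ are i.i.d.\ exponential with mean one, and independent of this sequence.
\item[(ii)] Given $(t_i,F(t_i))_{i\le k}$, the variables $r_{t_k}(x)$, $x\in F(t_k)$, are i.i.d.\ exponential with mean one. Moreover
\[U_k:=|u_{t_k}|=\sum_{i<k}\xi_i\,h(F(t_i)).\]
\item[(iii)] Let $A\subset V$ have $k$ elements, $1\le k<N$. Let $P_A$ and $\nu_A$ be the restrictions to $A$, and $\mathsf G_A=(I-P_A)^{-1}$. Then, with coordinatewise inequalities,
\[\P\big(O^{(k)}=A\big)=k!\,\Vol\big\{e\in\R_+^A:\ e\,\mathsf G_A\le\nu_A\mathsf G_A\big\}.\]
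\item[(iv)] The mean cost of the complete construction is
\[\E[\Cost(N)]=\E\Big[\max_{z\in V}\sum_{y\in V}E_y\big(h(\{z\})-H(y,z)\big)\Big].\]
\end{enumerate}
\end{theo}

\begin{rem}
The volume in $(iii)$ is a product over the connected components of $A$. Its factors play, on a general graph, the role of the piling propensities of \cite{MV}.
\end{rem}

\subsection{Main asymptotic results}

Let $q_t$ be the kernel of $e^{t\Delta}$ on $\T$, and let $\cG=\int_0^\infty(q_t-1)\,\d t$ be the Green function of $-\Delta$. It is bounded below. We write $\cG\mu$ for $\cG*\mu$. The energy of a finite measure is
\[\cE(\mu)=\iint\cG(x-y)\,\mu(\d x)\mu(\d y)=\sum_{k\in\Z^d\setminus\{0\}}\frac{|\hat\mu(k)|^2}{4\pi^2|k|^2}.\]
It is lower semicontinuous, and strictly convex on probability measures of finite energy. Let $W$ be a white noise on $\T$ and let $\Phi=\cG W$. Measures converge in the weak topology and compact sets in the Hausdorff topology. We use the convention $0\cdot\infty=0$.

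\subsubsection{Dimension at most three}

Here $\Phi$ is a continuous function. For $\lambda\ge0$ let $\rho_\lambda$ be the probability measure which maximises
\begin{equation}\label{eq:Qlow}
\cQ(\mu)=\int\Phi\,\d\mu-\frac\lambda2\,\cE(\mu),
\end{equation}
and set $c_\lambda=\int\Phi\,\d\rho_\lambda-\lambda\cE(\rho_\lambda)$. For $\lambda>0$ it exists and is unique by compactness and strict concavity. For $\lambda=0$ it is the Dirac mass at the maximiser of $\Phi$. This point is a.s.\ unique, as for every continuous Gaussian process on a compact metric space whose increments have non-zero variance \cite[Lemma 2.6]{KP}.

\begin{theo}\label{th:low}
Let $d\le3$.
\begin{enumerate}
\item[(i)] If $j\to\infty$ and $j/\sqrt N\to\lambda\in[0,\infty)$, then
\[\Big(\rho_n^{(j)},\ \frac1nF^{(N-j)},\ \frac{\kappa\,\Cost(N-j)}{n^{2+d/2}}\Big)\dd\big(\rho_\lambda,\ \supp\rho_\lambda,\ c_\lambda\big).\]
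Moreover $\kappa\,n^{-2-d/2}\,\Cost(N)\dd\max\Phi$.
\item[(ii)] If $d\in\{2,3\}$ and $\lambda>0$, then a.s.\ $\supp\rho_\lambda$ has Hausdorff and box dimension $d/2$.
\end{enumerate}
\end{theo}

\subsubsection{Dimension four and more}

Let $G$ be the Green function of the walk on $\Z^d$, and $g=G(0)>1$. Set
\[\beta=\frac1{\kappa g}\ \text{ if }d=4,\qquad\beta=0\ \text{ if }d\ge5,\qquad\gamma^2=\frac{\beta^2}{8\pi^2}.\]
Since $\beta\le8$, we always have $\gamma^2<1$. For $d=4$ the field $\beta\Phi$ has covariance $\beta^2\,\cG*\cG(x)=\gamma^2\log(1/|x|)+O(1)$. Its Gaussian multiplicative chaos is the random measure
\[M(\d x)=\lim_{t\to0}\exp\Big(\beta\,q_t*\Phi(x)-\frac{\beta^2}2\E\big[(q_t*\Phi(x))^2\big]\Big)\d x .\]
As $\gamma^2<4$, the limit exists in $L^2$ against continuous functions, and is a.s.\ non-zero \cite{Kah,Ber}. For $d\ge5$ we let $M$ be the Lebesgue measure. In both cases, for continuous $f$ and any real trigonometric polynomial $\psi$,
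\begin{equation}\label{eq:gmc}
\E\big[M(f)e^{iW(\psi)}\big]=e^{-\|\psi\|_2^2/2}\!\int f\,e^{i\beta\cG\psi},\qquad
\E\big[M(f)^2\big]=\iint f(x)f(y)\,e^{\beta^2\cG*\cG(x-y)}\d x\,\d y .
\end{equation}
The second formula shows that $M$ has finite energy a.s., and hence no atom.

For $\lambda\ge0$ there is a unique pair made of a probability measure $\rho_\lambda$ and a real number $c_\lambda$ such that
\begin{equation}\label{eq:liouville}
\rho_\lambda=\exp\big(-c_\lambda-\beta\lambda\,\cG\rho_\lambda\big)\,M
\end{equation}
(Lemma \ref{lem:liouville}). In particular $\rho_0=M/|M|$ and $c_0=\log|M|$. When $d=4$, equation \eqref{eq:liouville} says that $\Theta=\Phi-\lambda\cG\rho_\lambda-c_\lambda/\beta$ solves the \emph{elliptic Liouville equation}
\[-\Delta\Theta+\lambda\big({:}e^{\beta\Theta}{:}-1\big)=W-W(1),\qquad\text{where }\ {:}e^{\beta\Theta}{:}\ =e^{\beta(\Theta-\Phi)}M=\rho_\lambda .\]

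It remains to define the centring of the cost. Let $p^n_t(x)=e^{-t(I-P)}(0,x)$, and put
\[G_n(x)=\int_0^\infty\Big(p_t^n(x)-\frac1N\Big)\d t,\qquad Z_n=\prod_{x\in\T_n\setminus\{0\}}\Big(1-\frac{G_n(x)}{G_n(0)}\Big)^{-1}.\]
We will see in \eqref{eq:Z} that $\log Z_n=\frac{\gamma^2}2\log n+O(1)$.

\begin{theo}\label{th:high}
Let $d\ge4$.
\begin{enumerate}
\item[(i)] If $j\ge\log^2N$ and $j/\sqrt N\to\lambda\in[0,\infty)$, then
\[\Big(\rho_n^{(j)},\ \frac{\Cost(N-j)}{gN}-\log\frac{NZ_n}j\Big)\dd(\rho_\lambda,c_\lambda).\]
\item[(ii)] For each fixed $k\ge0$,
\[\Big(\sum_{x\in F^{(N-k)}}\delta_{x/n},\ \frac{\Cost(N-k)}{gN}-\log(NZ_n)\Big)\dd\Big(\sum_{i=1}^k\delta_{X_i},\ \log|M|-\log\Gamma_{k+1}\Big).\]
Here the $X_i$ are i.i.d.\ with law $M/|M|$ given $M$, and $\Gamma_{k+1}$ is an independent ${\sf Gamma}(k+1,1)$ variable.
\end{enumerate}
\end{theo}

\begin{rem}
The variable $-\log\Gamma_1$ has the Gumbel law. At first order, $\Cost(N)/(N\log N)\to g(1+\gamma^2/8)$ in probability. For the simple walk the limit is $g$ when $d\ge5$, and $g+1/(\pi^2g)$ when $d=4$.
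\end{rem}

\begin{rem}[About universality]
The universality of \cite{MV} survives asymptotically, among our walks, in dimensions two and three, since $\rho_\lambda$ does not depend on the step law. In dimension four it fails even in the limit. Indeed $\rho_\lambda$ is absolutely continuous with respect to $M$, which has dimension $4-\gamma^2/2$ \cite[Section 4]{RV}, and $\gamma$ depends on the walk through $\kappa g$.
\end{rem}

\subsection{Related works / Motivation}

On the circle, Chassaing and Louchard \cite{CL} found the window $N-\lambda\sqrt N$ and its link with the additive coalescent. Varin \cite{Var} studied cars performing random walks, and the limit of their cost at scale $n^{5/2}$ is in \cite{MV}. For $d=1$, Theorem \ref{th:low}$(i)$ thus describes known objects in another way. The limiting set is then a periodic version of the set of Lagrangian regular points of the Burgers equation with Brownian data. Sinai \cite{Sin} proved that the latter has dimension $1/2$, and Bertoin \cite{Bert} related that model to the additive coalescent. Theorem \ref{th:low}$(ii)$ is the analogue of Sinai's theorem in dimensions two and three.

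The particle dynamics is that of Diaconis and Fulton \cite{DF}. With constant capacities, \eqref{eq:fluid} is the divisible sandpile, which Levine and Peres \cite{LP} used as an \emph{approximation} of this dynamics. The field $\Phi$ appears in the study of divisible sandpiles on the torus \cite{LMPU,CHR}. Obstacle problems driven by white noise were considered by Nualart and Tindel \cite{NuT}.

Parking on the infinite lattice was introduced in \cite{DGJLS}. The closest work to ours is that of Bou-Rabee and Panagiotis \cite{BP1}. They find the order of magnitude of the number of visits to a site, at and near criticality, in every dimension. For $d\le3$ they show that the divisible sandpile gives the leading term, and they transfer its scaling limit \cite{BP2} to the particles. The scale of the cost in Theorem \ref{th:low}, and the appearance of an obstacle problem, are in line with their results. For $d\ge4$ they obtain the logarithmic order up to constants, and show that the usual sandpile can miss the leading term. Exponential capacities remove this error altogether, and this is what gives access to constants, to limit laws, and to the free set itself.

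Replacing a sequence of random choices by exponential thresholds is a classical device, used by Sellke \cite{Sel} for epidemics and by Rubin for urns (see \cite{Dav}). The point here is that the resulting dynamics solves the static problem \eqref{eq:fluid}. In dimension one, volume formulas related to Theorem \ref{th:exact}$(iii)$ are known for parking functions \cite{SP} and for mixed Eulerian numbers (see \cite{NT}).

Intermediate level sets of the planar discrete Gaussian free field converge to a multiplicative chaos \cite{BL}. Proposition \ref{pro:level} is a result of the same kind, for a field whose high values are not Gaussian. To identify the limit we borrow from Shamov \cite{Sha} the idea of characterising a chaos by shifts of the noise. Finally, a massive version of the elliptic Liouville equation on $\R^4$ was studied by Albeverio, De Vecchi and Gubinelli \cite{ADG}, who obtain from it the two-dimensional exponential quantum field. We know of no earlier derivation of such an equation from a particle system.

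\subsection{Proof of Theorem \ref{th:exact}}\label{sec:proofexact}

\paragraph{(A) Uniqueness.} Let $(u,r)$ and $(u',r')$ solve \eqref{eq:fluid} with $t<T$, and let $D=\{u>u'\}$. On $D$ we have $r=0$. As $|r|=T-t>0$, it follows that $D\ne V$, so $P_D^m\to0$ by irreducibility. On $D$ we also have $(u-u')(I-P)=r-r'\le0$. The restriction $v$ of $u-u'$ to $D$ therefore satisfies $v\le vP_D\le vP_D^2\le\cdots$, and $D$ must be empty. By symmetry $u=u'$.

\paragraph{(B) Construction.} For $F\ne\emptyset$, run the chain from $\nu$. Let $v_F(x)$ be the mean number of visits to $x$ strictly before $\tau_F$, and let $m_F$ be the law of the position at time $\tau_F$. Then
\[v_F(I-P)=\nu-m_F,\qquad v_F=0\text{ on }F,\qquad|v_F|=h(F).\]
Start from $(u_0,r_0)=(0,E)$. As long as $\{r_t>0\}=F$, let $\dot u_t=v_F$ and $\dot r_t=-m_F$. This preserves the linear equation in \eqref{eq:fluid}. The set $\{r_t>0\}$ decreases and $u_t$ vanishes on it. We have thus built the solution on $[0,T]$, and the formula for $U_k$ is clear.

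\paragraph{(C) Lack of memory.} Suppose that, given the past at time $t_k$, the rooms $r_{t_k}(x)$ on $F=F(t_k)$ are i.i.d.\ exponential with mean one. This holds for $k=0$. The times $r_{t_k}(x)/m_F(x)$ are then independent exponential variables, with rates $m_F(x)$ that add up to one. Their minimum $\xi_k$ is exponential with mean one, and the site where it is reached has law $m_F$. The remaining rooms are i.i.d.\ exponential with mean one, and these three objects are independent. Since $m_F$ is also the law of the place taken by the next car, $(i)$ and $(ii)$ follow by induction.

\paragraph{(D) The volume formula.} Fix $t>0$. Let $u=(t\nu_A-E_A)\mathsf G_A$ on $A$, and $u=0$ elsewhere. By (A), we have $t<T$ and $F(t)=V\setminus A$ if and only if
\[u\ge0\qquad\text{and}\qquad E_x>t\nu(x)+(uP)(x)\ \text{ for all }x\notin A.\]
These thresholds add up to $t-|E_A|$. Given $E_A=e$ with $u\ge0$, the second condition therefore has probability $\exp(|e|-t)$. The density of $E_A$ is $\exp(-|e|)$, so the event has probability
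\[\exp(-t)\Vol\{e\ge0:e\,\mathsf G_A\le t\nu_A\mathsf G_A\}.\]
The volume is proportional to $t^k$. By $(i)$ the same probability equals $\exp(-t)\frac{t^k}{k!}\P(O^{(k)}=A)$, which proves $(iii)$.

\paragraph{(E) The mean cost.} Let $\pi$ be the invariant law of $P$. Kac's formula gives $(I-P)H(\cdot,z)=1-\one_{\{z\}}/\pi(z)$. Integrating $H(\cdot,z)$ against the identity $0=E-T\nu+u_T(I-P)$, we get
\[\sum_yE_y\big(h(\{z\})-H(y,z)\big)=U_N-u_T(z)/\pi(z).\]
As $u_T\ge0$ vanishes at the last free site, the maximum over $z$ is $U_N$. Finally $\E[U_N]=\sum_{i<N}\E[h(F^{(i)})]=\E[\Cost(N)]$. \qed

\section{Reduction to a variational problem}\label{sec:var}

From now on $F^{(k)}=F(t_k)$. The trajectories of the cars are drawn conditionally on this sequence, independently of the rest, so they are independent of $(\xi_k)$. The letters $c,C$ denote positive constants which may change from line to line.

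\subsection{Comparison of the two costs}

\begin{lem}\label{lem:mart}
The process $\Cost(k)-U_k$ is a centred martingale. Its predictable quadratic variation at time $k$ is at most $2\sum_{i<k}h(F^{(i)})\,h^*(F^{(i)})$.
\end{lem}
\begin{proof}
Given the first $i$ trajectories and $\xi_0,\dots,\xi_{i-1}$, the next increment is $\tau_F-\xi_ih(F)$, where $F=F^{(i)}$. It is centred, with second moment $\E_\nu[\tau_F^2]$. Since $\tau_F^2\le2\sum_{m<\tau_F}(\tau_F-m)$, the Markov property bounds this by $2h(F)h^*(F)$.
\end{proof}

\subsection{The fluid on the torus}

Let $e_k(x)=e^{2\pi ik\cdot x}$ and $B_n=\Z^d\cap(-n/2,n/2]^d\setminus\{0\}$. For $k\in B_n$, write the eigenvalue of $I-P$ on $e_k(\cdot/n)$ as $\kappa n^{-2}\omega_n(k)$. Our assumptions on the step law give $\omega_n(k)\ge c|k|^2$, and $\omega_n(k)\to4\pi^2|k|^2$ for fixed $k$. Fourier inversion yields
\begin{equation}\label{eq:heat}
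|p_t^n(x)-1/N|\le C(1+t)^{-d/2}e^{-ct/n^2}.
\end{equation}
It also yields, for fixed $t>0$ and uniformly in $x$,
\begin{equation}\label{eq:split}
\kappa n^{d-2}G_n(x)=\int_0^tNp^n_{sn^2/\kappa}(x)\,\d s-t+q_t*\cG(x/n)+o(1).
\end{equation}

Convolution by $G_n$ is positive semidefinite, kills constants, and inverts $I-P$ on functions of mean zero. Put
\[\phi=G_nE,\qquad Q(r')=\langle r',\phi\rangle-\tfrac12\langle r',G_nr'\rangle,\]
where $\langle\cdot,\cdot\rangle$ is the scalar product of $\R^{\T_n}$. Fix $j$, and let $(u,r)$ be the fluid at time $t_{N-j}$. Let $\bar u=U_{N-j}/N$. Applying $G_n$ to \eqref{eq:fluid} gives
\begin{equation}\label{eq:obst}
u=\bar u+G_nr-\phi\ge0,\qquad\text{with equality on }F^{(N-j)}=\{r>0\}.
\end{equation}
For $j=0$ we have $r=0$ and $\min u=0$, so that
\begin{equation}\label{eq:max}
U_N=N\max\phi .
\end{equation}
For any $r'\ge0$, concavity gives $Q(r')-Q(r)\le\langle r'-r,\bar u-u\rangle\le\bar u(|r'|-|r|)$. In other words,
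\begin{equation}\label{eq:opt}
r\ \text{ maximises }\ Q(r')-\bar u\,|r'|\ \text{ over all }r'\ge0 .
\end{equation}

For $j\ge1$ we identify $r'$ with the measure $\mu[r']=j^{-1}\sum_xr'(x)\delta_{x/n}$, and we set $\mu_n=\mu[r]$. By Theorem \ref{th:exact}$(ii)$,
\begin{equation}\label{eq:lln}
\E\big[(\mu_n(f)-\rho_n^{(j)}(f))^2\big]\le\|f\|_\infty^2/j .
\end{equation}
When $j\to\infty$ it is thus enough to study $\mu_n$, and $|\mu_n|\to1$ in probability. The noise $W$ will be the limit of
\[W_n(\psi)=N^{-1/2}\sum_x(E_x-1)\psi(x/n),\]
in the sense of finite-dimensional distributions over trigonometric polynomials $\psi$.

\subsection{Convergence of maximisers}

The next deterministic lemma is a form of the usual $\Gamma$-convergence argument. Let $\cM$ be the set of finite positive measures on $\T$, and $\cM_n$ the set of those carried by $\T_n/n$.

\begin{lem}\label{lem:gamma}
Let $\cQ_n:\cM_n\to\R$ and $\cQ:\cM\to[-\infty,\infty)$. Assume that:
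\begin{enumerate}
\item[(a)] if $\sigma_n\to\sigma$, then $\limsup\cQ_n(\sigma_n)\le\cQ(\sigma)$;
\item[(b)] for each $\sigma$ there are $\sigma_n\in\cM_n$ with $|\sigma_n|\to|\sigma|$ and $\liminf\cQ_n(\sigma_n)\ge\cQ(\sigma)$;
\item[(c)] $\cQ$ has a unique maximiser $\rho$ among probability measures, and $s\mapsto\cQ(s\rho)$ is finite and differentiable on $(0,\infty)$.
\end{enumerate}
Suppose that $\mu_n$ maximises $\sigma\mapsto\cQ_n(\sigma)-\ell_n|\sigma|$ on $\cM_n$, and that $|\mu_n|\to1$. Then $\mu_n\to\rho$ and $\ell_n\to\frac{\d}{\d s}\cQ(s\rho)|_{s=1}$.
\end{lem}
\begin{proof}
By (a) and compactness, $\cQ_n(\mu_n)$ is bounded above. Comparing $\mu_n$ with the sequences given by (b) for $2\rho$ and $\rho/2$ shows that $\ell_n$ is bounded. By (a) and (b), any limit point $(\mu,\ell)$ of $(\mu_n,\ell_n)$ satisfies $\cQ(\mu)-\ell\ge\cQ(\sigma)-\ell|\sigma|$ for all $\sigma$. The choice $\sigma=\rho$ gives $\mu=\rho$, and the choices $\sigma=s\rho$ identify $\ell$.
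\end{proof}

By a diagonal argument, it suffices to check (b) on a class of measures that approximates each $\sigma$ with $\cQ(\sigma)>-\infty$, both in mass and in the value of $\cQ$.

\section{Asymptotics in dimension at most three}\label{sec:low}

\subsection{The limiting obstacle problem}

Fix $\lambda>0$. For a continuous function $\Psi$ on $\T$, let $\mu=\mu^\Psi$ maximise $\int\Psi\,\d\mu-\frac12\cE(\mu)$ among positive measures of mass $\lambda$. Set
\[v=v^\Psi=\ell+\cG\mu-\Psi,\qquad K^\Psi=\{v=0\},\]
where the constant $\ell$ is chosen so that $\int v\,\d\mu=0$. Adding a constant to $\Psi$ changes neither $\mu$ nor $v$. For $\Psi=\Phi$ we have $\mu=\lambda\rho_\lambda$ and $\ell=c_\lambda$.

The first order condition at $\mu$ reads $\int v\,\d\sigma\ge0$ for every probability measure $\sigma$ of finite energy. In particular $q_t*v\ge0$. The definition of $\cG$ gives, at every point,
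\begin{equation}\label{eq:mean}
v=q_t*v+\int_0^tq_s*\mu\,\d s-\lambda t+q_t*\Psi-\Psi .
\end{equation}
Letting $t\to0$ shows that $v\ge0$ everywhere. As $v$ is lower semicontinuous, $K^\Psi$ is closed. It carries $\mu$, so it contains $\supp\mu$.

\begin{lem}\label{lem:contact}
Almost surely $K^\Phi=\supp\rho_\lambda$.
\end{lem}
\begin{proof}
Let $B$ be a small open ball, and $b\ge0$ a smooth function with $\{b>0\}=B$. Let $\mathcal A$ be the set of $\Psi$ such that $\mu^\Psi(B)=0$ and $K^\Psi\cap B\ne\emptyset$. Take $\Psi\in\mathcal A$ and $s>0$. Replacing $\Psi$ by $\Psi-sb$ does not increase the functional anywhere, and leaves its value at $\mu^\Psi$ unchanged. So the maximiser is the same, and $v^{\Psi-sb}=v^\Psi+sb>0$ on $B$. Each line of direction $b$ thus meets $\mathcal A$ at most once.

Condition on the part of $W$ orthogonal to $\Delta b$. Then $\Phi$, modulo constants, has a non-degenerate Gaussian law on such a line. Hence $\P(\Phi\in\mathcal A)=0$. It remains to let $B$ range over a countable basis.
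\end{proof}

\subsection{Proof of Theorem \ref{th:low}$(i)$}

\paragraph{(A) The field.} The function
\[\Phi_n=\mathrm{Re}\sum_{k\in B_n}\omega_n(k)^{-1}W_n(e_{-k})\,e_k\]
satisfies $\Phi_n(x/n)=\kappa n^{d/2-2}\phi(x)$. The variables $W_n(e_k)$, $k\in B_n$, are orthonormal, and $\sum_k|k|^{-7/2}<\infty$. Hence $\E[(\Phi_n(x)-\Phi_n(y))^2]\le C|x-y|^{1/2}$. By Rosenthal's inequality, each $L^p$ norm of a linear combination of the $E_x-1$ is at most $C_p$ times its $L^2$ norm. Kolmogorov's criterion now shows that $(\Phi_n)$ is tight in $C(\T)$ and that $\E\|\Phi_n\|_\infty\le C$. The Fourier coefficients converge in law, so $\Phi_n\dd\Phi$. By Skorokhod's representation theorem we may assume that a.s.\ $\Phi_n\to\Phi$ uniformly and $|\mu_n|\to1$.

\paragraph{(B) The measure.} For $\sigma=\mu[r']$ set
\[\cQ_n(\sigma)=\frac{\kappa n^{d/2-2}}j\,Q(r')=\int\Phi_n\,\d\sigma-\frac j{2\sqrt N}\sum_{k\in B_n}\frac{|\hat\sigma(k)|^2}{\omega_n(k)},\qquad\ell_n=\kappa n^{d/2-2}\,\bar u .\]
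We apply Lemma \ref{lem:gamma} with $\cQ$ as in \eqref{eq:Qlow}. Condition (a) follows from Fatou's lemma, and (c) is clear. If $\sigma$ has a trigonometric polynomial $f$ as density, then (b) holds with $\sigma_n=N^{-1}\sum_xf(x/n)\delta_{x/n}$. A general $\sigma$ is approximated by its Fej\'er means. By \eqref{eq:opt} we conclude that $\mu_n\to\rho_\lambda$ and $\ell_n\to c_\lambda$.

\paragraph{(C) The set.} The support of $\mu_n$ is $F^{(N-j)}/n$, so every point of $\supp\rho_\lambda$ is a limit of rescaled free sites. Conversely, suppose that $x_n\in F^{(N-j)}$ and $x_n/n\to x$ along a subsequence. By \eqref{eq:obst},
\[\Phi_n(x_n/n)=\ell_n+\kappa n^{d/2-2}\,G_nr(x_n).\]
Drop the non-negative integral in \eqref{eq:split} and let $n\to\infty$. This gives
\[\Phi(x)\ge c_\lambda+\lambda\big(q_t*\cG\rho_\lambda(x)-t\big)\qquad\text{for all }t>0.\]
If $\lambda=0$, then $x$ is the maximiser of $\Phi$. If $\lambda>0$, letting $t\to0$ gives $v^\Phi(x)\le0$, so $x\in\supp\rho_\lambda$ by Lemma \ref{lem:contact}. This proves the Hausdorff convergence.

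\paragraph{(D) The cost.} By (B) and \eqref{eq:max}, both claims on the cost hold with $U$ in place of $\Cost$. Moreover $\sum_i\E[h(F^{(i)})]=\E[U_N]\le Cn^{2+d/2}$, and
\[H(x,y)=N\big(G_n(0)-G_n(x-y)\big)\le Cn^2\sum_{k\in B_n}|k|^{-2}=o(n^{2+d/2}).\]
Since $h^*\le\max H$, Lemma \ref{lem:mart} gives $\Cost(k)-U_k=o(n^{2+d/2})$ in $L^2$, uniformly in $k$. \qed

\subsection{Proof of Theorem \ref{th:low}$(ii)$}

Write $\mu,v,K$ for $\mu^\Phi,v^\Phi,K^\Phi$, and let $\alpha=2-d/2$. Note that $d-2+\alpha=d/2$. For $0<\alpha'<\alpha$ we have $\sum_k|k|^{2\alpha'-4}<\infty$, so by Kolmogorov's criterion $\Phi$ is H\"older continuous of every order less than $\alpha$. Thus, for each such $\alpha'$, the events
\[\Omega_A=\big\{\|\Phi\|_\infty\le A\ \text{ and }\ \lambda t+\|\Phi-q_t*\Phi\|_\infty\le At^{\alpha'/2}\text{ for all }t\le1\big\}\]
increase to an event of probability one as $A\to\infty$. Constants may now depend on $A$, $\lambda$ and the exponents. On $\Omega_A$, \eqref{eq:mean} gives
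\begin{equation}\label{eq:reg}
q_t*v(x)+\int_0^tq_s*\mu(x)\,\d s\le At^{\alpha'/2}\qquad(x\in K,\ t\le1).
\end{equation}

\paragraph{(A) Lower bound.} For $t=\eps^2$, the integral in \eqref{eq:reg} is at least $c\,\eps^{2-d}\mu(B(x,\eps))$. Hence $\mu(B(x,\eps))\le C\eps^{d-2+\alpha'}$ for $x\in K$. The mass distribution principle, with $\alpha'\uparrow\alpha$, shows that $K$ has Hausdorff dimension at least $d/2$.

\paragraph{(B) Raising the obstacle near a contact point creates mass.} Fix a small $\eta>0$, and take $\alpha'$ with $\alpha'(1+\eta)>\alpha$. Let $b_0:\R^d\to[0,1]$ be smooth, equal to $1$ on $B(0,2)$, and supported in $B(0,3)$. For $z\in\T$ and small $\eps$, set
\[b=\eps^\alpha\,b_0\big((\cdot-z)/\eps\big),\qquad\mu'=\mu^{\Phi+b},\qquad m=\mu'(B(z,3\eps)).\]
We claim that, for all small enough $\eps$, on $\Omega_A$,
\begin{equation}\label{eq:claim}
K\cap B(z,\eps)\ne\emptyset\quad\Longrightarrow\quad m\ge c\,\eps^{d/2+2\eta}.
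\end{equation}

The function $f=v^{\Phi+b}-v+b$ equals $\cG(\mu'-\mu)$ plus a constant. Both $v$ and $v^{\Phi+b}$ are non-negative, and they vanish on the supports of $\mu$ and $\mu'$ respectively. So $\int f\,\d\mu\ge0$ and $\int f\,\d\mu'\le\eps^\alpha m$, whence
\[\cE(\mu'-\mu)=\int f\,\d(\mu'-\mu)\le\eps^\alpha m .\]
Let $x\in K\cap B(z,\eps)$, and let $\sigma$ have density $q_t(\cdot-x)$ with $t=\eps^{2+2\eta}$. Then $\int b\,\d\sigma\sim\eps^\alpha$, while $\int v\,\d\sigma=o(\eps^\alpha)$ by \eqref{eq:reg}. Thus $\int f\,\d\sigma\ge\eps^\alpha/2$. The Cauchy--Schwarz inequality for $\cE$ gives
\[\eps^\alpha\Big(\frac12-\frac m\lambda\Big)\le\int f\,\d\Big(\sigma-\frac{\mu'}\lambda\Big)\le\cE\Big(\sigma-\frac{\mu'}\lambda\Big)^{1/2}(\eps^\alpha m)^{1/2}.\]
Comparing $\mu'$ with the uniform measure of mass $\lambda$ shows that $\cE(\mu')\le C$. The Fourier formula gives $\cE(\sigma)\le C\eps^{2-d-2\eta}$ for $d=2,3$. So either $m\ge\lambda/4$ or $m\ge c\,\eps^{\alpha+d-2+2\eta}$, and \eqref{eq:claim} follows.

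\paragraph{(C) Upper bound.} Up to a constant, $\Phi+b=\cG(W-\Delta b)$. By the choice of $\alpha$, the norm $\|\Delta b\|_2$ does not depend on $\eps$. The Cameron--Martin density of this shift is therefore bounded in $L^{1/\eta}$. By \eqref{eq:claim}, H\"older's inequality and Markov's inequality,
\[\P\big(\Omega_A,\ K\cap B(z,\eps)\ne\emptyset\big)\le C\,\P\big(\mu(B(z,3\eps))\ge c\,\eps^{d/2+2\eta}\big)^{1-\eta}\le C\eps^{(d/2-2\eta)(1-\eta)}.\]
Here we used that $\E[\mu(B(z,3\eps))]\le C\eps^d$, by translation invariance. Cover $\T$ by $C\eps^{-d}$ balls of radius $\eps$, and apply Markov's inequality and the Borel--Cantelli lemma along $\eps=2^{-i}$. On $\Omega_A$, the upper box dimension of $K$ is a.s.\ at most $d-(d/2-2\eta)(1-\eta)$. Let $A\to\infty$ and then $\eta\to0$. Lemma \ref{lem:contact} completes the proof. \qed

\section{Asymptotics in dimension four and more}\label{sec:high}

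In this section $d\ge4$, $j\to\infty$ and $j/\sqrt N\to\lambda\in[0,\infty)$. In particular $j/N\le Cn^{-2}$. We prove Theorem \ref{th:high}$(i)$ for the fluid.

\subsection{The high points of the field}

Let $|z|$ be the Euclidean distance from $z$ to $0$ in $\T_n$, and put
\[a_z=\frac{G_n(z)}{G_n(0)},\qquad S(z)=\sum_ya_ya_{z-y}.\]
Then $a$ is even, $a_0=1$ and $\sum_za_z=0$. The following estimates are justified in Appendix \ref{app:green}.

\begin{lem}\label{lem:green}
We have $G_n(0)=g+O(n^{2-d})$ and $S(0)=\gamma^2\log n+O(1)$. There is $a^*\in(0,1)$ such that, for large $n$ and $z\ne0$,
\[-Cn^{2-d}\le a_z\le\min\big(a^*,\,C|z|^{2-d}\big),\qquad S(z)\le\gamma^2\log(n/|z|)+C.\]
For each $\eps>0$, uniformly on $|z|\ge\eps n$,
\[\sqrt N\,a_z=\beta\,\cG(z/n)+o(1),\qquad S(z)=\beta^2\,\cG*\cG(z/n)+o(1).\]
\end{lem}

Let $\Lambda(s)=\log\E[e^{s(E_0-1)}]=-\log(1-s)-s$. On compact subsets of $(-\infty,1)$ we have $\Lambda(s)=s^2/2+O(|s|^3)$. Since $\sum_z|a_z|^3\le C$,
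\begin{equation}\label{eq:Z}
\log Z_n=\sum_{z\ne0}\Lambda(a_z)-1=\tfrac12S(0)+O(1).
\end{equation}
We recentre the field at a level which about $j$ sites exceed:
\[L=\log\frac{NZ_n}j,\qquad\chi_x=\frac{\phi(x)}{G_n(0)}-L=\sum_za_{x-z}E_z-L,\qquad\Pi_n=\frac1j\sum_x\delta_{(x/n,\,\chi_x)}.\]
We also use the weight $w(s)=\min(e^{2s},e^{s/2})$.

\begin{lem}[Two-point estimates]\label{lem:two}
There is $\delta\in(0,1/2)$ with the following properties.
\begin{enumerate}
\item[(i)] $\displaystyle\sum_{x,y:\ 0<|x-y|\le n^\delta}\E[w(\chi_x)w(\chi_y)]\le Cj\,n^{-2\delta}$.
\item[(ii)] Uniformly for $|x-y|>n^\delta$ and $s,s'\in\R$, the density of $(\chi_x,\chi_y)$ at $(s,s')$ is at most
\[(1+o(1))\,\Big(\frac jN\Big)^2\,e^{S(x-y)}\exp\Big(-\frac{s+s'}{1+a_{x-y}}\Big).\]
\item[(iii)] The variables
\[R_n=\frac1j\sum_{x\ne y}w(\chi_x)w(\chi_y)\,|x-y|^{2-d}\Big(\frac n{|x-y|}\Big)^\delta\]
have bounded expectation.
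\end{enumerate}
\end{lem}
\begin{proof}
$(i)$ Fix $\theta\in(1,2)$ with $\theta(1+a^*)<2$, and let $\delta=(\theta-1)/(d+2)$. For $x\ne y$, the numbers $b_z=\theta(a_{x-z}+a_{y-z})/2$ are at most $\theta(1+a^*)/2<1$. They satisfy $\sum b_z=0$, $\sum b_z^2\le\theta^2S(0)$ and $\sum|b_z|^3\le C$. As $w(s)\le e^{\theta s/2}$, formula \eqref{eq:Z} gives
\[\E[w(\chi_x)w(\chi_y)]\le e^{-\theta L+\sum_z\Lambda(b_z)}\le C\,\frac jN\Big(\frac jN\,n^{\gamma^2\theta/2}\Big)^{\theta-1}\le C\,\frac jN\,n^{1-\theta}.\]
There are at most $CNn^{\delta d}$ pairs in the sum, and $(i)$ follows.

$(ii)$ Let $b=a_{x-y}=O(n^{-2\delta})$, and now set $b_z=(a_{x-z}+a_{y-z})/(1+b)$. Write $\sum'$ for sums over $z\notin\{x,y\}$, so that $\sum'b_z=-2$. Given the other capacities, the map $(E_x,E_y)\mapsto(\chi_x,\chi_y)$ is affine with determinant $1-b^2$, and
\[E_x+E_y=\frac{\chi_x+\chi_y+2L}{1+b}-{\sum}'b_zE_z .\]
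Drop the constraint $E_x,E_y\ge0$ and integrate over the other capacities. The density is then at most
\begin{equation}\label{eq:dens}
\frac1{1-b^2}\exp\Big(-\frac{s+s'+2L}{1+b}+{\sum}'\Lambda(b_z)-2\Big).
\end{equation}
For each $z\notin\{x,y\}$, one of the numbers $a_{x-z},a_{y-z}$ is $O(n^{-2\delta})$ and the other is at most $a^*$. So all the arguments of $\Lambda$ stay in a compact subset of $(-\infty,1)$. There,
\[\Lambda\Big(\frac{t+t'}{1+b}\Big)=\Lambda(t)+\Lambda(t')+tt'+O\Big(\big(|b|+\min(|t|,|t'|)\big)(t^2+t'^2)\Big).\]
Summing over $z$ and using \eqref{eq:Z}, we obtain
\[{\sum}'\Lambda(b_z)-2=2\log Z_n+S(x-y)+O(n^{-2\delta}\log n).\]
Since $bL\to0$ and $e^{-L}Z_n=j/N$, the bound \eqref{eq:dens} gives $(ii)$.

$(iii)$ By $(i)$, the pairs at distance at most $n^\delta$ contribute $O(n^{-\delta})$. By $(ii)$ and Lemma \ref{lem:green}, the others contribute at most
\[C\,\frac jN\sum_{z\ne0}|z|^{2-d}(n/|z|)^{\delta+\gamma^2}\le C\,\frac jN\,n^2\le C,\]
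because $\delta+\gamma^2<2$.
\end{proof}

\begin{pro}\label{pro:level}
Jointly with $W_n\dd W$, the finite measures $w(s)\,\Pi_n(\d x,\d s)$ on $\T\times\R$ converge in law to $M(\d x)\,w(s)e^{-s}\d s$.
\end{pro}
\begin{proof}
Fix $x$ and write $\chi_x=E_x+Y-L$, with $Y=\sum_{z\ne x}a_{x-z}E_z$. Then $\E[e^Y]=Z_n$. Let $\tilde\P$ have density $e^Y/Z_n$. Under $\tilde\P$ the $E_z$, $z\ne x$, are independent and exponential with means $(1-a_{x-z})^{-1}$. A change of variable in $E_x$ gives, for any bounded function $\Xi$ of the capacities,
\begin{equation}\label{eq:tilt}
\E[\Xi]=\frac jN\int_\R e^{-s}\,\tilde\E\big[\one_{Y\le s+L}\ \Xi|_{E_x=s+L-Y}\big]\,\d s .
\end{equation}
In particular the density of $\chi_x$ is at most $(j/N)e^{-s}$. As $w(s)e^{-s}$ is integrable, the measures $w\Pi_n$ are tight. Let $(W,w\Pi)$ be a subsequential limit of $(W_n,w\Pi_n)$. Take $f\ge0$ continuous with compact support on $\T\times\R$, and set $\bar f(x)=\int f(x,s)e^{-s}\d s$. It suffices to show that $\Pi(f)=M(\bar f)$ a.s.

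Under $\tilde\P$, the variable $Y$ has mean $S(0)+O(1)$ and variance $O(\log n)$. On the other hand $L-S(0)\ge(2-\gamma^2/2)\log n-C$. So the indicator in \eqref{eq:tilt} tends to one in probability, for bounded $s$.

Next let $\psi$ be a real trigonometric polynomial. The value $E_x=s+L-Y$ is of order $\log n$, so its contribution to $W_n(\psi)$ is negligible. Under $\tilde\P$ the sum of the other terms has variance $\|\psi\|_2^2+o(1)$, and mean
\[N^{-1/2}\sum_{z\ne x}\big(a_{x-z}+O(a_{x-z}^2)\big)\psi(z/n)=\beta\,\cG\psi(x/n)+o(1),\]
by Lemma \ref{lem:green}. It is asymptotically Gaussian by Lyapunov's theorem. All these estimates are uniform in $x$. Apply \eqref{eq:tilt} to $\Xi=f(x/n,\chi_x)e^{iW_n(\psi)}$ and sum over $x$. With \eqref{eq:gmc}, this gives
\[\E\big[\Pi_n(f)e^{iW_n(\psi)}\big]\longrightarrow e^{-\|\psi\|_2^2/2}\int\bar f\,e^{i\beta\cG\psi}=\E\big[M(\bar f)e^{iW(\psi)}\big].\]

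We turn to $\E[\Pi_n(f)^2]$. The diagonal terms contribute $O(1/j)$, and the pairs at distance at most $n^\delta$ contribute $o(1)$ by Lemma \ref{lem:two}$(i)$. For the other pairs use Lemma \ref{lem:two}$(ii)$, Lemma \ref{lem:green} and dominated convergence. We get
\[\limsup_n\E[\Pi_n(f)^2]\le\iint\bar f(x)\bar f(y)\,e^{\beta^2\cG*\cG(x-y)}\d x\,\d y=\E[M(\bar f)^2].\]
In particular $\Pi_n(f)$ is uniformly integrable, so the first limit yields $\E[\Pi(f)\mid W]=M(\bar f)$. Fatou's lemma yields $\E[\Pi(f)^2]\le\E[M(\bar f)^2]$. Together these force $\Pi(f)=M(\bar f)$.
\end{proof}

\subsection{The limiting functional}

Let $\Ent(\sigma|M)=\int f\log f\,\d M$ if $\sigma=fM$, and $\Ent(\sigma|M)=+\infty$ if $\sigma$ is not absolutely continuous. The classical dual formula for the entropy reads
\begin{equation}\label{eq:dual}
|\sigma|-\Ent(\sigma|M)=\inf_{v\in C(\T)}\Big(\int e^v\,\d M-\int v\,\d\sigma\Big).
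\end{equation}
In this section we take
\[\cQ(\sigma)=|\sigma|-\Ent(\sigma|M)-\frac{\beta\lambda}2\,\cE(\sigma).\]

\begin{lem}\label{lem:liouville}
The functional $\cQ$ has a unique maximiser $\rho$ among probability measures. The pair $\big(\rho,\frac\d{\d s}\cQ(s\rho)|_{s=1}\big)$ is the unique solution of \eqref{eq:liouville}.
\end{lem}
\begin{proof}
The functional is upper semicontinuous, strictly concave where it is finite, and finite at $M/|M|$. So the maximiser $\rho=fM$ exists and is unique. We have $f>0$ $M$-a.e. Otherwise, replacing $\rho$ by $(1-\eps)\rho+\eps M/|M|$ would gain a term of order $\eps\log(1/\eps)$ and lose only $O(\eps)$.

Now perturb $\rho$ into $(1+\eps\psi)\rho$, with $\psi$ bounded and $\rho(\psi)=0$. This shows that $\log f+\beta\lambda\cG\rho$ is $M$-a.e.\ constant. Integrating against $\rho$, the constant is $\Ent(\rho|M)+\beta\lambda\cE(\rho)=-\frac\d{\d s}\cQ(s\rho)|_{s=1}$.

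Conversely, a solution $\rho'$ of \eqref{eq:liouville} has a bounded density, since $\cG$ is bounded below. It therefore has finite entropy and energy, and $\cQ(\rho')-\cQ(\rho)=\Ent(\rho|\rho')+\frac{\beta\lambda}2\cE(\rho-\rho')\ge0$. Hence $\rho'=\rho$.
\end{proof}

\subsection{Convergence of the fluid}

\begin{pro}\label{pro:fluid}
Let $\ell_n=\bar u/G_n(0)-L$. Then $(\rho_n^{(j)},\ell_n)\dd(\rho_\lambda,c_\lambda)$. The same holds with $U_{N-j}/(gN)-L$ in place of $\ell_n$.
\end{pro}
\begin{proof}
The second claim follows from the first, because $(G_n(0)-g)L\to0$. It is enough to prove the first along a further subsequence of any given subsequence. By Skorokhod's theorem we may then assume that, almost surely, the convergence in Proposition \ref{pro:level} holds, $|\mu_n|\to1$, and $R_n$ has a finite limit.

For $\sigma=\mu[r']$ set $\cQ_n(\sigma)=j^{-1}\big(Q(r')/G_n(0)-L|r'|\big)$. Then $\cQ_n=\mathcal D_n-\frac12\mathcal I_n$, where
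\[\mathcal D_n(\sigma)=\frac1j\sum_x\Big(r'(x)\chi_x-\frac{r'(x)^2}2\Big),\qquad\mathcal I_n(\sigma)=\frac1j\sum_{x\ne y}a_{x-y}\,r'(x)r'(y).\]
The term $\mathcal D_n$ will produce the entropy, and $\mathcal I_n$ the energy. By \eqref{eq:opt}, $\mu_n$ maximises $\cQ_n-\ell_n|\cdot|$. In view of \eqref{eq:lln} and Lemma \ref{lem:liouville}, it remains to check conditions (a) and (b) of Lemma \ref{lem:gamma}.

Let $\zeta_\eps:\T\to[0,1]$ be continuous, equal to $0$ on $B(0,\eps)$ and to $1$ outside $B(0,2\eps)$. Split $\mathcal I_n=\mathcal I_n^{\rm far}+\mathcal I_n^{\rm near}$ using the weights $\zeta_\eps((x-y)/n)$ and $1-\zeta_\eps((x-y)/n)$. If $\sigma_n\to\sigma$, Lemma \ref{lem:green} gives
\begin{equation}\label{eq:far}
\mathcal I_n^{\rm far}(\sigma_n)\longrightarrow\beta\lambda\iint(\zeta_\eps\cG)(x-y)\,\sigma(\d x)\sigma(\d y).
\end{equation}
When $\sigma$ has no atom, the right side tends to $\beta\lambda\cE(\sigma)$ as $\eps\to0$.

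\medskip\noindent\emph{Condition (a).} Let $\sigma_n\to\sigma$. For real numbers $r',\chi,v$ with $r'\ge0$ we have
\begin{equation}\label{eq:young}
r'\chi-\tfrac12r'^2\le\tfrac12(\chi+v)_+^2-r'v,\qquad\text{with equality if }r'=(\chi+v)_+ .
\end{equation}
For $v\in C(\T)$, the function $\frac12(s+v(x))_+^2$ is at most $Cw(s)$, and its integral against $e^{-s}\d s$ is $e^{v(x)}$. By Proposition \ref{pro:level},
\[\limsup\mathcal D_n(\sigma_n)\le\int e^v\,\d M-\int v\,\d\sigma .\]
So $\limsup\mathcal D_n(\sigma_n)\le|\sigma|-\Ent(\sigma|M)$, by \eqref{eq:dual}.

Since $ja_z\ge-C$, the sequence $\mathcal I_n(\sigma_n)$ is bounded below. This settles the case of infinite entropy. If the entropy is finite, $\sigma$ has no atom. We have $\mathcal I_n^{\rm near}(\sigma_n)\ge-C\,\sigma_n^{\otimes2}(|x-y|\le2\eps)$. Using \eqref{eq:far} and letting $\eps\to0$, we get $\liminf\mathcal I_n(\sigma_n)\ge\beta\lambda\cE(\sigma)$, which proves (a).

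\medskip\noindent\emph{Condition (b).} First let $\sigma=e^vM$ with $v\in C(\T)$. Take $r'(x)=(\chi_x+v(x/n))_+$ and $\sigma_n=\mu[r']$. Proposition \ref{pro:level} gives $\sigma_n\to\sigma$. By the equality case of \eqref{eq:young}, it also gives
\[\mathcal D_n(\sigma_n)\to\int(1-v)e^v\,\d M=|\sigma|-\Ent(\sigma|M).\]
Since $r'(x)\le Cw(\chi_x)$, we have $|\mathcal I_n^{\rm near}(\sigma_n)|\le C\eps^\delta R_n$. With \eqref{eq:far} this yields $\cQ_n(\sigma_n)\to\cQ(\sigma)$.

Now let $\sigma=fM$ with $\cQ(\sigma)>-\infty$. Truncate $f$ between $1/A$ and $A$. Then approximate the truncated function, $M$-a.e., by continuous functions with the same bounds. In both steps the mass and the value of $\cQ$ converge, by dominated convergence. For the energy term, which matters only if $\beta\lambda>0$, this uses the fact that $(1+f)M$ has finite energy. This proves (b).
\end{proof}

\section{Cost of the construction in dimension four and more}\label{sec:cost}

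We write $X_n=O_\P(x_n)$ when $X_n/x_n$ is tight.

\subsection{Proof of Theorem \ref{th:high}$(i)$}

By Proposition \ref{pro:fluid}, we only have to show that $(\Cost(N-j)-U_{N-j})/N\to0$ in probability.

Let $j'=\lfloor j/2\rfloor$. Proposition \ref{pro:fluid}, applied to $j$ and to $j'$, gives $U_{N-j'}-U_{N-j}=O_\P(N)$. Both $h(F^{(i)})$ and $h^*(F^{(i)})$ are non-decreasing in $i$. So this difference is at least $h(F^{(N-j)})\sum_{N-j\le i<N-j'}\xi_i$, and $h(F^{(N-j)})=O_\P(N/j)$.

Mean hitting times are the same in discrete and in continuous time, and $p^n_{n^2}\le C/N$ by \eqref{eq:heat}. Hence $h^*(F)\le n^2+Ch(F)$ for every $F$. As $n^2\le CN/j$, we get $h^*(F^{(N-j)})=O_\P(N/j)$.

Finally, by \eqref{eq:max} and Jensen's inequality,
\[\sum_{i<N}\E[h(F^{(i)})]=N\,\E[\max\phi]\le2NG_n(0)\Big(\log N+\sum_z\Lambda(a_z/2)\Big)\le CN\log N .\]
The predictable quadratic variation in Lemma \ref{lem:mart}, at time $N-j$, is thus $O_\P(N^2\log N/j)$. This is negligible compared with $N^2$, since $j\ge\log^2N$. Stop the martingale before its predictable variation exceeds $\eps N^2$, apply Chebyshev's inequality, and let $\eps\to0$. \qed

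\subsection{Proof of Theorem \ref{th:high}$(ii)$}

Take $j=\lceil\log^2N\rceil$. Call a set \emph{sparse} if its points are at mutual distances greater than $n^\delta$, with $\delta$ as in Lemma \ref{lem:two}.

\paragraph{(A) The last $j$ free sites are sparse.} By \eqref{eq:obst}, every $x\in F^{(N-j)}$ satisfies
\[\chi_x=\ell_n+\sum_ya_{x-y}r(y)\ge\ell_n-Cn^{2-d}|r| .\]
The right side is tight by Proposition \ref{pro:fluid}. Since $jn^{-2\delta}\to0$, Lemma \ref{lem:two}$(i)$ shows that $F^{(N-j)}$ is sparse with probability tending to one.

\paragraph{(B) One car and a sparse set.} Let $F$ be sparse, with $i\ge1$ elements, and fix $s>0$. For a car starting from a uniform site, let
\[m_x=\E\big[e^{-s\tau_F/N};\ \text{the car parks at }x\big],\qquad m=\sum_{x\in F}m_x\le1 .\]
Put $s_N=N(e^{s/N}-1)$, and consider the resolvent
\[\mathsf R(x)=\sum_{l\ge0}e^{-s(l+1)/N}P^l(0,x)=\int_0^\infty e^{-s_Nt/N}p_t^n(x)\,\d t=\frac1{s_N}+G_n(x)+O\Big(\frac{\log n}N\Big).\]
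The error term comes from \eqref{eq:heat}, which gives $\int_0^\infty t\,|p_t^n(x)-1/N|\,\d t\le C\log n$.

The uniform law is invariant, so the strong Markov property gives $1/s_N=\sum_{x\in F}m_x\mathsf R(y-x)$ for each $y\in F$. By sparseness and Lemma \ref{lem:green}, this reads
\[g\,m_y=\frac{1-m}s+O(n^{-2\delta}).\]
Summing over $y$ gives $1-m=gs/(i+gs)+O(n^{-2\delta})$. Therefore, uniformly in $F$ and $y$,
\begin{equation}\label{eq:onecar}
m_y=\frac1{i+gs}+O(n^{-2\delta}).
\end{equation}

\paragraph{(C) The last cars.} Condition on the first $N-j$ cars, and assume that $F^{(N-j)}$ is sparse. Set
\[Y_n=j\,\exp\Big(-\frac{\Cost(N-k)-\Cost(N-j)}{gN}\Big).\]
Let $B\subset F^{(N-j)}$ have $k$ elements, and let $p>0$. Multiply the estimates \eqref{eq:onecar}, with $s=p/g$, along each of the $(j-k)!$ orders in which $F^{(N-j)}\setminus B$ can be filled. Since $j^2n^{-2\delta}\to0$, we obtain for the conditional expectation, uniformly,
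\[\E\big[Y_n^p;\ F^{(N-k)}=B\big]=(1+o(1))\binom jk^{-1}j^p\prod_{i=k+1}^j\frac i{i+p}=(1+o(1))\binom jk^{-1}\E\big[\Gamma_{k+1}^p\big].\]
Gamma laws are determined by their moments. Apply the method of moments to the measures weighted by $Y_n$, and then remove the weight. No mass is lost at $0$, since the limit on $(0,\infty)$ has total mass one. So, asymptotically, $Y_n$ has the law of $\Gamma_{k+1}$ and $F^{(N-k)}$ is an independent uniform $k$-subset of $F^{(N-j)}$, whatever the past.

By part $(i)$ with $\lambda=0$,
\[\Big(\rho_n^{(j)},\ \frac{\Cost(N-j)}{gN}-\log\frac{NZ_n}j\Big)\dd\Big(\frac M{|M|},\ \log|M|\Big).\]
Subtracting $\log Y_n$ from the second coordinate gives $\Cost(N-k)/(gN)-\log(NZ_n)$. A uniform $k$-subset of $F^{(N-j)}/n$ becomes a $k$-sample of $M/|M|$. This proves $(ii)$. \qed

\section*{Conclusion}

On the circle, exact computations are possible because the law of the free set does not depend on the policy. For Markovian policies on any graph, they are possible because the free set is that of a fluid with exponential capacities. The asymptotics then depend on how the field $\phi=G_nE$ becomes large. For $d\le3$ this happens through macroscopic fluctuations of the capacities. For $d\ge5$ it happens through one large capacity. In dimension four both effects are of order $\log n$, and together they produce the Liouville equation.

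Theorem \ref{th:exact} also covers walks with a drift and non-uniform arrivals, whose asymptotics we have not studied. It does not cover policies that look at the current configuration, such as driving to the nearest free site. We do not know whether these have the same limits in dimensions two and three.

\appendix

\section{Table of notation}

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Notation&Meaning&Section\\ \hline
$F^{(k)}$, $\Cost(k)$&free set and total number of steps after $k$ cars&1.2\\
$h$, $h^*$, $H$&mean hitting times&1.2\\
$\rho_n^{(j)}$&empirical measure of the last $j$ free sites&1.2\\
$E$, $u$, $r$, $U_k$&capacities, emitted fluid, room left, fluid cost&1.3\\
$G$, $G_n$, $\cG$&Green functions of $\Z^d$, $\T_n$ and $\T$&1.4\\
$W$, $\Phi$, $M$&white noise, the field $\cG W$, its chaos&1.4\\
$\rho_\lambda$, $c_\lambda$&limiting measure and cost&1.4\\
$\phi$, $Q$, $\mu_n$&discrete field, functional and maximiser&2.2\\
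$a$, $S$, $\chi$&normalised Green function, $a*a$, recentred field&4.1\\ \hline
\end{tabular}
\end{center}

\section{Justification of Lemma \ref{lem:green}}\label{app:green}

Let $p_t$ be the continuous time kernel of the walk on $\Z^d$. We use two standard facts \cite[Chapter 2 and Theorem 4.3.1]{LL}:
\[p_t(x)\le C(1+t)^{-d/2},\qquad G(x)=\frac{C_d}\kappa|x|^{2-d}+O(|x|^{-d}),\quad\text{with }C_4=\frac1{4\pi^2}.\]
A path from $0$ to $x$ in time $t$ moves by at least $|x|/2$ during one of its two halves. Markov's inequality for the moment of order $d+2$ then gives $p_t(x)\le Ct|x|^{-d-2}$.

Represent $z\in\T_n$ in $[-n/2,n/2]^d$. Then
\[G_n(z)-G(z)=\int_0^{n^2}\sum_{k\ne0}p_t(z+nk)\,\d t-n^{2-d}+\int_{n^2}^\infty\Big(p_t^n(z)-\frac1N-p_t(z)\Big)\d t=O(n^{2-d}),\]
by these bounds and \eqref{eq:heat}. The ratio $G(z)/g$ is the probability that the walk hits $z$. It tends to zero at infinity, and it is less than one for $z\ne0$, by symmetry and transience. This proves the claims on $G_n(0)$ and the bounds on $a_z$.

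For $|z|\ge\eps n$, the integral in \eqref{eq:split} is at most $C_\eps t^2$. Letting $n\to\infty$ and then $t\to0$ gives $\kappa n^{d-2}G_n(z)=\cG(z/n)+o(1)$. The estimate on $\sqrt Na_z$ follows, for $d=4$ and for $d\ge5$.

Next write $S(z)=N^{-1}\sum_y(\sqrt Na_y)(\sqrt Na_{z-y})$, with $|z|\ge\eps n$. For small $\eta$, the terms with $|y|\le\eta n$ or $|z-y|\le\eta n$ contribute at most $C_\eps\eta^2+o(1)$. The others form a Riemann sum. This gives the limit of $S(z)$.

If $d\ge5$, then $S(z)\le S(0)\le C$, and the proof is complete. If $d=4$, then
\[a_y^2=\frac{\beta^2}{16\pi^4}|y|^{-4}+O\big(|y|^{-6}+n^{-2}|y|^{-2}\big).\]
The unit sphere of $\R^4$ has area $2\pi^2$. Hence $\sum_{|y|>R}a_y^2=\gamma^2\log(n/R)+O(1)$ for $1\le R\le n$, which gives the estimate on $S(0)$. In $S(z)$, the terms with $|y|\le2|z|$ contribute $O(1)$. By the Cauchy--Schwarz inequality, the others contribute at most $\sum_{|y|>|z|}a_y^2$. \qed

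\end{document}
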